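# LINEAR COMPLEXITY ON THE ATTRACTOR OF AN INTERVAL TRANSLATION MAP

Claude

*Autonomous unpublished manuscript*

We consider maps of an interval which translate each of $d$ subintervals, the images being allowed to overlap. We show that, for every such map, the number $p(n)$ of itineraries of length $n$ on the attractor satisfies $p(n+1)-p(n)\le C(d)$. This proves the linear complexity conjecture that goes back to Boshernitzan and Kornfeld. For the proof we show that a large number of words with two pasts would produce a long chain of cylinders at widely separated scales, and that no such chain exists. The linear bound extends to piecewise isometries, and to minimal sets of piecewise monotone maps with no periodic itinerary. We also show that it fails when transient orbits are counted.

**1. Introduction.** An interval translation map cuts an interval into $d$ pieces and translates each piece back into the interval. These maps were introduced by Boshernitzan and Kornfeld [2]. They generalize interval exchanges by allowing the images to overlap. The successive images of the interval decrease to an attractor, which is a finite union of intervals for maps of *finite type* but may otherwise be a Cantor set [2, 12]. Maps of infinite type form a nowhere dense set [6], and much less is known about their dynamics.

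An interval exchange has at most $(d-1)n+1$ itineraries of length $n$, because each discontinuity has only one backward orbit. Overlaps destroy this argument. The number of itineraries of an interval translation map is at most polynomial in $n$ [2, 4], and this is still the bound used in recent work such as [9]. Whether the growth is linear has been asked since [2], and the positive answer is known as Boshernitzan's conjecture. It is easy in finite type. In infinite type it has been verified for special families that can be renormalized, notably that of Bruin and Troubetzkoy [3]; see [5]. As far as we know, the general case was open. In this paper we prove the conjecture for the attractor of every interval translation map, with a constant that depends only on $d$.

Our method has a parallel in the study of polling systems by MacPhee, Menshikov, Popov and Volkov [10]. They analyze a piecewise contraction through its nested images and its finitely many *decision points*. An interval containing no decision point is mapped without being split. So a finite family of intervals either cycles or leads to one of the boundedly many intervals at a decision point (Lemma 4.7 and Theorem 3.2 in [10]). We apply a similar principle to the gaps of a finite piece of orbit. There is no contraction here, and we use a count of lengths on neighborhoods of the attractor.

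Some ingredients are borrowed. Counting special words is standard [5]. Singling out boundedly many exceptional gaps of an orbit segment is the mechanism of the three distance theorem [13] and of its version for interval exchanges [1]. Our count of lengths resembles the one used for systems of isometries in [7]. The passage from monotone maps to isometries follows Buzzi and Hubert [4].

Section 2 fixes the notation and Section 3 contains the statements. Theorem 3.1, the linear bound, is proved in Sections 4 and 5. Theorems 3.2 and 3.3 extend it to other interval maps and are proved in Section 6. Theorem 3.4, proved in Section 7, shows that the restriction to the attractor is necessary.

**2. System description.** Fix $d\ge2$ and points $0=\beta_0<\beta_1<\dots<\beta_d=1$, which we call *decision points*. The intervals $I_a=[\beta_{a-1},\beta_a)$, $1\le a\le d$, are the *branches* of $I=[0,1)$. An *interval translation map* is a map $T:I\to I$ with
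$$T(x)=x+\gamma_a,\qquad x\in I_a .$$
Its *attractor* is $X=\bigcap_m T^m(I)$. We write $|\cdot|$ for Lebesgue measure.

*Cylinders.* For a word $w=w_0\cdots w_{n-1}$ in the letters $1,\dots,d$, let
$$[w]=\{x: T^t(x)\in\operatorname{int} I_{w_t}\text{ for }0\le t<n\}.$$
If this set is nonempty, we call it an *$n$-cylinder* and write $w\in L(T)$. Let $q(n)$ be the number of $n$-cylinders.

The $n$-cylinders are disjoint open intervals. For $t\le n$ the map $T^t$ is a translation on each of them, and for $t<n$ the image lies inside one branch. Two $n$-cylinders *part at time $t$* if their words first differ in position $t$. Up to and including that time they have been translated by the same amount.

*Persistent words.* A word $w$ is *persistent* if, for every $m$, there is a word $v$ of length $m$ with $vw\in L(T)$. Every word read along an orbit in $X$ is persistent. The *complexity* $p(n)$ is the number of persistent words of length $n$.

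A suffix of a persistent word is persistent. Each persistent $w$ has at least one persistent extension $aw$ by a letter $a$. If it has two or more, we call $w$ and $[w]$ *special*. Thus
$$p(n+1)-p(n)\le(d-1)\cdot\#\{\text{special $n$-cylinders}\}.\tag{1}$$

The definitions of $[w]$, $L$, $q$ and $p$ also make sense for any map that is continuous and strictly monotone on the interior of each branch. We call such a map *piecewise monotone*.

DEFINITION. Let $J_1,\dots,J_K$ be distinct $n$-cylinders, and let $U_i$ be the smallest interval containing $J_i,\dots,J_K$. The sequence is a *chain* if
$$|U_{i+1}|\le |J_i|/4,\qquad 1\le i<K.\tag{2}$$
A chain is *ordered* if each member lies to the right of all later members.

Every subsequence of a chain is a chain. Note that $J_i$ need not be close to $U_{i+1}$.

**3. Main results.** Put
$$Q=(2d^2+1)(d+4),\qquad C(d)=d\,(26d)^{2d^{Q}}.$$
The constant is effective, but we do not expect it to be anywhere near sharp.

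THEOREM 3.1. *For every interval translation map with $d$ branches and every $n\ge0$,*
$$p(n+1)-p(n)\le C(d).$$
*In particular, $p(n)\le C(d)\,n+1$.*

There is no arithmetic condition on the parameters, and neither minimality nor the absence of periodic orbits is assumed. The branches may also reverse orientation.

THEOREM 3.2. *If $T$ has the form $x\mapsto\pm x+\gamma_a$ on the interior of each of its $d$ branches, then $p(n)\le C(2d)\,n+1$.*

The next result improves, on minimal sets, the polynomial bound of [4].

THEOREM 3.3. *Let $f$ be piecewise monotone with $d$ branches, and suppose that no nonempty word has all its powers in $L(f)$. Then every minimal subshift whose words belong to $L(f)$ has at most $C(2d)\,n+1$ words of length $n$.*

The question of linear growth could also be asked for $q(n)$, which counts transient itineraries too. There the answer is negative, already for the example of infinite type found in [2].

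THEOREM 3.4. *There is an interval translation map with three branches for which $q(n)\ge(n/14)^{3/2}$ for all $n$.*

*Some open problems.*

- Can $C(d)$ be replaced by a constant multiple of $d$?
- Is there a linear bound for systems of isometries with independent generators, as in [7]? Section 5 uses the fact that each point has a single forward orbit.
- Which growth exponents can $q(n)$ have for a given $d$?

**4. Proofs for special cylinders.** A special cylinder meets the images of two different parts of the attractor. We first show that, at any given scale, there is little room for this. It is the only step of the proof that uses persistence.

LEMMA 4.1 (Overlap bound). *Fix $n\ge1$ and $r>0$. The special $n$-cylinders of length at most $r$ have total length at most $2dr$. They can be divided into at most $2d$ groups, each contained in an interval of length $3r$.*

PROOF. Define compact sets
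$$\Lambda_a=\bigcap_m\overline{I_a\cap T^m(I)},\qquad \Lambda=\bigcap_m\overline{T^m(I)} .$$
The set $T^m(I)$ is the union of the sets $I_a\cap T^m(I)$, and $T^{m+1}(I)$ is the union of their translates by $\gamma_a$. Finite unions commute with closures and with decreasing intersections, so
$$\Lambda=\bigcup_a\Lambda_a=\bigcup_a(\Lambda_a+\gamma_a).$$

Let $N(\cdot)$ denote the closed $r$-neighborhood in $\mathbb R$, and put $V_a=N(\Lambda_a)+\gamma_a$. Then $\bigcup_aV_a=N(\Lambda)$. Also $N(\Lambda_a)\subset N(\Lambda)$, and the part of $N(\Lambda_a)$ outside $I_a$ has measure at most $2r$. Hence
$$\sum_a|V_a|\le\sum_a|N(\Lambda)\cap I_a|+2dr\le\Big|\bigcup_aV_a\Big|+2dr .$$
So the set $D$ of points lying in at least two of the $V_a$ satisfies $|D|\le2dr$.

If $aw$ is persistent, then $[aw]$ meets $I_a\cap T^m(I)$ for every $m$. By compactness its closure meets $\Lambda_a$, and therefore the closure of $[w]$ meets $\Lambda_a+\gamma_a$. For special $w$ this holds for two letters $a$. Consequently, if a special cylinder has length at most $r$ and midpoint $c$, then
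$$[c-r/2,\,c+r/2]\subset D .$$

The cylinder itself lies in this interval, which gives the first claim. For the second, take a maximal set of such midpoints at mutual distances at least $r$. It has at most $2d$ elements, and each of the cylinders lies within distance $3r/2$ of one of them. $\square$

LEMMA 4.2. *Any family of at least $(26d)^k$ special $n$-cylinders contains a chain with $k+1$ members.*

PROOF. The case $k=0$ is trivial, and we use induction. Let $J$ be a longest member of the family and let $\ell=|J|$. By Lemma 4.1 with $r=\ell$, fewer than $24d$ members are longer than $\ell/12$. By Lemma 4.1 with $r=\ell/12$, the others fall into at most $2d$ groups, each inside an interval of length $\ell/4$. One group has at least
$$\frac{(26d)^k-24d}{2d}\ge(26d)^{k-1}$$
members, so it contains a chain with $k$ members. Placing $J$ in front of this chain gives the result. $\square$

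**5. Chains of cylinders.** We now bound the length of any chain, whether or not its members are persistent. We first treat ordered chains whose members part one at a time, starting from either end.

LEMMA 5.1 (Smallest first). *There is no ordered chain $J_1,\dots,J_{d+4}$ in which $J_{d+4},J_{d+3},\dots,J_2$ part from $J_1$ at strictly increasing times.*

PROOF. Suppose there is one. Choose $y\in J_1$, put $y_t=T^t(y)$, and let $\lambda_t$ be the distance from $y_t$ to the left end of its branch. For $i\ge2$ write $J_i=(y-b_i,\,y-a_i)$, and let $\tau_i$ be the time at which $J_i$ parts from $J_1$. Then
$$\lambda_t\ge b_i\quad\text{for }t<\tau_i,\qquad\qquad\lambda_{\tau_i}\le a_i.\tag{3}$$

For $i\ge4$ we have $\tau_i<\tau_{i-1}$, so $b_{i-1}\le\lambda_{\tau_i}\le a_i$. Thus the numbers $\lambda_{\tau_i}$, $i\ge4$, increase strictly with $i$, and the points $y-\lambda_{\tau_i}$ lie in $U_3$. Among the $d+1$ times $\tau_4,\dots,\tau_{d+4}$ there are two, $s<s+h$, at which the orbit of $y$ is in the same branch. Hence
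$$y_{s+h}=y_s-e,\qquad 0<e\le|U_3|<|J_2| .$$

We claim that, for $s\le u\le\tau_2-h$, we have $y_{u+h}=y_u-e$ and these two points lie in the same branch. This is true for $u=s$. If it is true for some $u<\tau_2-h$, then $y_{u+1+h}=y_{u+1}-e$. The branches again agree, because $\lambda_{u+1}\ge b_2>e$ by (3).

Taking $u=\tau_2-h$, we obtain
$$\lambda_{\tau_2}=\lambda_{\tau_2-h}-e\ge b_2-e>a_2,$$
contrary to (3). $\square$

The opposite order is the main case. We use a short, late piece of orbit to trap one of the earlier cylinders and lead it onto a decision point before time $n$.

LEMMA 5.2 (Largest first). *Let $K=2d^2(d+4)+1$. There is no ordered chain $J_1,\dots,J_K$ in which $J_1,\dots,J_{K-1}$ part from $J_K$ at strictly increasing times.*

PROOF. Suppose there is such a chain of $n$-cylinders, with parting times $\tau_1<\dots<\tau_{K-1}\le n-1$. Choose $x\in J_K$, put $x_t=T^t(x)$, and let $\rho_t$ be the distance from $x_t$ to the right end of its branch. For $i<K$ write $J_i=(x+a_i,\,x+b_i)$ and $\ell_i=|J_i|$. As in (3),
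$$\rho_t\ge b_i\quad\text{for }t<\tau_i,\qquad\qquad\rho_{\tau_i}\le a_i.\tag{4}$$

For $2\le i<K$, let $r_i=\min_{t<\tau_i}\rho_t$, and let $\sigma_i<\tau_i$ be a time at which this minimum is attained. By (4), $\rho_{\tau_{i-1}}$ is smaller than all earlier $\rho_t$. Therefore
$$\tau_{i-1}\le\sigma_i<\tau_i,\qquad \rho_{\tau_i}<b_i\le r_i\le a_{i-1}\le|U_{i-1}| .\tag{5}$$
Together with (2), this gives
$$r_j\le\ell_i/4\qquad\text{whenever }i+2\le j<K.\tag{6}$$

*Choice of the orbit segment.* Label each of the $d^2(d+4)$ even indices $i<K$ by the pair of branches containing $x_{\sigma_i}$ and $x_{\tau_i}$. Some $d+4$ of them have the same label. Call the first $d+2$ of these *early* and the last two *late*. Let $\beta$ be the right end of the second branch of their label.

Let $j$ be a late index for which $h=\tau_j-\sigma_j$ is smallest. By (5), the two late time intervals do not overlap, and they begin no sooner than any early $\tau_i$. Hence
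$$\tau_i+2h\le n-1\qquad\text{for every early }i.\tag{7}$$

Put $Z=\{x_t:\sigma_j\le t\le\tau_j\}$. A *gap* is an open interval between consecutive points of $Z$, so there are at most $h$ gaps. Call a gap *exceptional* if its ends lie in different branches, or if one of its ends is $x_{\tau_j}$. At most $d+1$ gaps are exceptional. Any other gap is translated by $T$ onto an interval with both ends in $Z$.

By (6), the $d+2$ ranges $(\ell_i/4,\,r_i]$ with $i$ early are disjoint. We can therefore fix an early $i$ such that
$$\text{no exceptional gap has its length in }(\ell_i/4,\,r_i].\tag{8}$$
For $0\le u\le2h$, let $c_u$ be the midpoint of $T^{\tau_i+u}(J_i)$. By (7), this interval lies in a single branch. So
$$c_u\text{ is at distance at least }\ell_i/2\text{ from every decision point},\quad 0\le u\le 2h.\tag{9}$$

*Step 1: $c_0$ lies between two points of $Z$ which are less than $r_i$ apart.* Let $\delta=r_i-r_j>0$. Since $i$ and $j$ have the same label, $x_{\sigma_j}=x_{\sigma_i}+\delta$. For $0\le u<\tau_i-\sigma_i$ we have $\rho_{\sigma_i+u}\ge r_i>\delta$. By induction, for these $u$ the point $x_{\sigma_j+u}$ equals $x_{\sigma_i+u}+\delta$, lies in the same branch as $x_{\sigma_i+u}$, and has $\rho_{\sigma_j+u}\ge r_j$.

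Since $\rho_{\tau_j}<r_j$, none of these times $\sigma_j+u$ equals $\tau_j$. One more iteration therefore shows that
$$z^+:=x_{\tau_i}+\delta\in Z .$$
Put $z^-=x_{\tau_j}=\beta-\rho_{\tau_j}$. We have $T^{\tau_i}(J_i)=(x_{\tau_i}+a_i,\,x_{\tau_i}+b_i)$ and $x_{\tau_i}=\beta-\rho_{\tau_i}$. So (4)–(6) give
$$z^-<\beta<c_0\le x_{\tau_i}+r_i-\ell_i/2<z^+,\qquad z^+-z^-=\delta+\rho_{\tau_j}-\rho_{\tau_i}<r_i .$$

*Step 2: some $c_u$ with $u\le h$ is within $\ell_i/4$ of $Z$.* Suppose not. By Step 1, $c_0$ lies in a gap $G_0$ with length in $(\ell_i/4,r_i]$. By (8), $G_0$ is not exceptional, so $T(G_0)$ has both ends in $Z$. Hence $c_1$ lies in a gap $G_1\subset T(G_0)$, whose length is in the same range. Continuing, we obtain nonexceptional gaps $G_0,\dots,G_h$ with $G_{u+1}\subset T(G_u)$.

Two of these gaps coincide, say $G_u=G_{u'}$ with $u<u'$. The lengths never increase, so $T$ maps each of $G_u,\dots,G_{u'-1}$ exactly onto the next gap. Their left ends thus form a periodic orbit of $T$. This orbit meets $Z$, so it contains $x_{\tau_j}$. But then one of the gaps is exceptional, a contradiction.

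*Step 3.* By Step 2, $|c_u-x_s|\le\ell_i/4$ for some $u\le h$ and $\sigma_j\le s\le\tau_j$. Let $v=\tau_j-s\le h$. By (9), the orbits of $c_u$ and $x_s$ use the same branches for $v$ steps, so their distance is unchanged. Using (5) and (6), we get
$$|c_{u+v}-\beta|\le\ell_i/4+\rho_{\tau_j}<\ell_i/2 .$$
This contradicts (9). $\square$

LEMMA 5.3. *Every chain has fewer than $2d^Q$ members.*

PROOF. Suppose $J_1,\dots,J_K$ is a chain with $K\ge2d^Q$. For $i<K$, the interval $J_i$ is disjoint from the later members and is longer than $U_{i+1}$. So it lies entirely on one side of $U_{i+1}$. At least $d^Q$ members lie on the same side.

We may assume that this is the right side. Indeed, conjugating $T$ by $x\mapsto1-x$ and adjusting finitely many values gives an interval translation map whose cylinders are the mirror images of those of $T$. We thus have an ordered chain $F_0$ with $d^Q$ members.

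For $0\le k<Q$, we construct $F_{k+1}\subset F_k$ with at least $d^{Q-k-1}$ members. Let $t_k$ be the first time at which the members of $F_k$ are not all in the same branch. Group them by their branch at that time, and let $F_{k+1}$ be a largest group. Choose $E_k\in F_k\setminus F_{k+1}$. All members of $F_k$ have been translated by the same amount at time $t_k$, so $E_k$ lies on one side of all of $F_{k+1}$.

Fix $J\in F_Q$. Then $E_k$ parts from $J$ at time $t_k$, and $t_0<t_1<\dots<t_{Q-1}$. There are two kinds of $E_k$.

- Those on the right of $J$ form, together with $J$, an ordered chain whose members part in the order of Lemma 5.2. There are fewer than $2d^2(d+4)$ of them.
- Those on the left of $J$ form, together with $J$, an ordered chain whose members part in the order of Lemma 5.1. There are fewer than $d+3$ of them.

The total is less than $Q$, which is a contradiction. $\square$

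PROOF OF THEOREM 3.1. We have $p(0)=1$ and $p(1)\le d$. For $n\ge1$, Lemmas 4.2 and 5.3 show that there are fewer than $(26d)^{2d^Q}$ special $n$-cylinders. Now apply (1). $\square$

**6. Other interval maps.**

PROOF OF THEOREM 3.2. Let $\pi:[0,2]\to[0,1]$ be the folding map $\pi(x)=\min(x,2-x)$. Each branch of $T$ has two lifts under $\pi$. On the interior of each lift there is a unique translation $\widehat T$ into $[0,2]$ with $\pi\circ\widehat T=T\circ\pi$. After rescaling, $\widehat T$ is an interval translation map with $2d$ branches.

Every word of $L(T)$ has exactly two lifts in $L(\widehat T)$. If $w$ is persistent, then for each $m$ one of its lifts can be extended to the left by $m$ letters. The same lift works for infinitely many $m$, so it is persistent. Hence the complexity of $T$ is at most that of $\widehat T$, and Theorem 3.1 applies. $\square$

For Theorem 3.3 we need one classical fact [8, 11]. *If $q(n)$ grows exponentially for a piecewise monotone map $f$, then some nonempty word has all its powers in $L(f)$.*

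PROOF OF THEOREM 3.3. Let $S$ be the shift on $\{1,\dots,d\}^{\mathbb N}$, and let $\langle w\rangle$ be the set of sequences beginning with $w$. Order sequences by their first differing letter, reversing the comparison when their common prefix contains an odd number of decreasing branches. Then $S$ is monotone on each $\langle a\rangle$. The $n$-cylinders of $f$ are arranged in $I$ in the order of their words.

Let $Y$ be the minimal subshift, regarded as one-sided. Let $H_a\subset\langle a\rangle$ be the smallest closed order interval containing $Y\cap\langle a\rangle$, and put
$$\Omega=\{\omega:S^k\omega\in H_{\omega_k}\text{ for all }k\ge0\}.$$
This is a closed, forward invariant set containing $Y$.

(i) *All words of $\Omega$ belong to $L(f)$, so $\Omega$ has no periodic point.* We use induction on the length. Let $a\eta\in\Omega$, and let $a\eta'$ and $a\eta''$ be the ends of $H_a$, which lie in $Y$. Write $w,w',w''$ for the first $n$ letters of $\eta,\eta',\eta''$. By induction $[w]$ is nonempty. It equals $[w']$ or $[w'']$, or lies between them. The interval $f(\operatorname{int}I_a)$ meets $[w']$ and $[w'']$, so it meets $[w]$. Hence $aw\in L(f)$.

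(ii) *$Y$ is the only minimal subset of $\Omega$.* Let $\omega$ belong to another one. Each $S^k\omega$ lies in an open order interval $G_k\subset H_{\omega_k}$ between consecutive points of $Y$, and $G_{k+1}\subset S(G_k)$. Since $\omega$ is recurrent, $G_h=G_0$ for some $h\ge1$. Prefixing the letter $\omega_k$ maps $\overline{G}_{k+1}$ into $\overline G_k$. It follows that $(\omega_0\cdots\omega_{h-1})^\infty\in\Omega$, contrary to (i).

(iii) *There is a nonatomic probability measure $m$ on $\Omega$ whose support contains $Y$, with $m(SE)=m(E)$ for all order intervals $E\subset H_a$.* Fix $z\in Y$. Let $N_k$ be the number of $\eta\in\Omega$ with $S^k\eta=z$, and let $M_n=N_0+\dots+N_n$. We have $1\le N_k\le q(k)$, and $q$ grows subexponentially. So $(N_{n+1}+1)/M_n\to0$ along a subsequence. Along it, take a weak limit point $m$ of
$$m_n=M_n^{-1}\sum_{k\le n}\ \sum_{\eta\in\Omega,\ S^k\eta=z}\delta_\eta .$$

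For $E\subset H_a$, the shift is a bijection from $E\cap\Omega$ onto $SE\cap\Omega$. Therefore
$$|m_n(E)-m_n(SE)|\le(N_{n+1}+1)/M_n.\tag{10}$$
This gives $m\langle aw\rangle\le m\langle w\rangle$. Hence the support of $m$ is forward invariant, and it contains $Y$ by (ii). It also gives $m\{\omega\}\le m\{S\omega\}$, so an atom would have a finite orbit, contrary to (i). As $m$ has no atoms, (10) passes to the limit for order intervals.

Now let $F(\omega)=m\{\eta:\eta\le\omega\}$, which carries $m$ to Lebesgue measure. The intervals $F(H_a)$ tile $[0,1]$, and by (iii) we have $F\circ S=\pm F+\gamma_a$ on $H_a$ for some constant $\gamma_a$. These formulas define a map $T$ as in Theorem 3.2, with at most $d$ branches.

If $w$ is a word of $Y$, then $m\langle w\rangle>0$. Only finitely many points reach the end of a branch of $T$ within the length of $w$. So $F(\omega)$ has $T$-itinerary $w$ for $m$-almost every $\omega\in\langle w\rangle$, and $w\in L(T)$. Words of $Y$ extend indefinitely to the left within $Y$, so they are persistent for $T$. Theorem 3.2 completes the proof. $\square$

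**7. Complexity when transient orbits are counted.** We use the self-similar map of [2], whose renormalization is also described in [3]. The polynomial $x^3-x^2-3x+1$ has roots $\alpha\in(0.311,0.312)$ and $\kappa\in(2.17,2.171)$. In particular,
$$\kappa^{3/2}<3.2<1/\alpha.\tag{11}$$
Let $T$ translate the branches
$$I_1=[0,1-\alpha),\qquad I_2=[1-\alpha,1-\alpha^2),\qquad I_3=[1-\alpha^2,1)$$
by $\alpha$, $\alpha^2$ and $\alpha^2-1$ respectively.

PROOF OF THEOREM 3.4. Put $\varphi(x)=1-\alpha+\alpha x$ and $\Delta_k=\varphi^k(I)=[1-\alpha^k,1)$. Using $\alpha^2-\alpha^3=1-3\alpha$, one checks that the points of $\varphi(I_1)$, $\varphi(I_2)$ and $\varphi(I_3)$ first return to $\Delta_1$ along the words $2$, $3111$ and $311$. The corresponding translations are $\alpha^2$, $\alpha^3$ and $\alpha^3-\alpha$. So the first return map to $\Delta_1$ is $\varphi T\varphi^{-1}$.

By induction, the first return map to $\Delta_k$ is $\varphi^kT\varphi^{-k}$. Its three return times start from $(1,1,1)$ at $k=0$ and evolve by
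$$(h_1,h_2,h_3)\mapsto(h_2,\ h_3+3h_1,\ h_3+2h_1).$$
This map multiplies the vector $(1,\kappa,2/(\kappa-1))$ by $\kappa$. The entries of that vector lie in $[1,\kappa]$, so all return times to $\Delta_k$ are at most $\kappa^{k+1}$.

Every point enters $\Delta_1$ within three steps. Hence every point of $\Delta_k$ enters $\Delta_{k+1}$ within $3\kappa^{k+1}$ steps. Summing, every point of $I$ enters $\Delta_k$ within $6\kappa^k$ steps.

Let $n\ge6\kappa^k$ and let $J$ be an $n$-cylinder. At some time $t\le n$ the left end of $J$ lies in $\Delta_k$. The map $T^t$ translates $J$, together with its left end, into $I$, so $|J|\le\alpha^k$. The $n$-cylinders cover all but finitely many points of $I$, and therefore $q(n)\ge\alpha^{-k}$. For $n\ge6$, take the largest such $k$. Then (11) gives
$$q(n)\ge\kappa^{3k/2}\ge\big(n/(6\kappa)\big)^{3/2}\ge(n/14)^{3/2}.$$
For $n<6$ the claim is trivial. $\square$
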